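\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\def\bR{{\mathbf{R}}}
\def\bE{{\mathbf{E}}}
\def\cX{{\cal X}}
\def\cY{{\cal Y}}
\def\cU{{\cal U}}
\def\cS{{\cal S}}
\def\cP{{\cal P}}
\def\cL{{\cal L}}
\def\cN{{\cal N}}
\def\Xs{{\cX_{\rm s}}}
\def\mM{{\mathfrak{M}}}
\def\mR{{\mathfrak{R}}}
\def\mS{{\mathfrak{S}}}
\def\Tr{{\mathop{\rm Tr}}}
\def\KL{{\mathrm{KL}}}
\def\Risk{{\mathrm{Risk}}}
\def\RiskOpt{{\mathrm{RiskOpt}}}
\def\Opt{{\mathrm{Opt}}}
\def\prox{{\mathrm{prox}}}
\def\Argmin{\mathop{\rm Argmin}}
\def\half{\tfrac12}
\def\qed{\ \hfill$\square$\par\smallskip}
\newcommand{\wh}[1]{{\widehat{#1}}}

\title{On Near-Optimality of Convex Regularization\\ in Recovery from Indirect Observations}
\author{Claude}
\date{Autonomous unpublished manuscript}

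\begin{document}
\maketitle

\begin{abstract}
We ask how well a linear image of a signal can be recovered from an indirect observation in Gaussian noise by least squares with a convex penalty, when the penalty is ours to choose. With every prior distribution of the signal we associate a convex penalty, obtained from the optimal transport of the law of the observation to the law of the noise. Using it, we prove that for every symmetric convex compact signal set, all sensing and decoding matrices, and every norm, some convex penalty is minimax optimal within a logarithmic factor. For the prediction error, neither convexity nor symmetry of the signal set is needed. Here we obtain oracle inequalities with the best possible constant and determine, within a logarithmic factor, the smallest risk that convex regularization can attain on an arbitrary bounded set. The results are statistical: we do not claim that the penalties can be computed in polynomial time.
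\end{abstract}

\section{Introduction}
\subsection{Motivation}
Our subject is the following inverse problem:
\begin{quote}{\em
An unknown signal $x$ from a known set $\cX\subset\bR^n$ is observed through
\begin{equation}\label{obs}
\omega=Ax+\sigma\xi\in\bR^m,\qquad \xi\sim\cN(0,I_m).
\end{equation}
The task is to approximate the vector $Bx\in\bR^\nu$ in a prescribed norm $\|\cdot\|$. The noise level $\sigma>0$ and the matrices $A$, $B$ are known and otherwise arbitrary.}
\end{quote}
The method most often applied to it is {\sl convex regularization}. One chooses a convex function $\phi$, computes
\begin{equation}\label{reg}
\wh x^\phi(\omega)\in\Argmin_{u\in\bR^n}\left\{\half\|\omega-Au\|_2^2+\phi(u)\right\},
\end{equation}
and reports $B\wh x^\phi(\omega)$. Ridge regression, the Lasso, total variation and nuclear norm regularization, and Maximum Likelihood on a convex set are all of this form. The usual theory of (\ref{reg}), see \cite{BB} and references therein, starts from a penalty and describes the signals and operators on which it works, by means of source conditions, restricted eigenvalues, and the like. We ask the opposite question: {\sl given the problem, how far is the best convex penalty from the best of all estimates?}

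Much of the available evidence is discouraging. Quadratic penalties produce linear estimates, which can lose a power of the dimension on the $\|\cdot\|_1$-ball \cite{DLM}. The indicator of $\cX$ produces the Maximum Likelihood estimate, which can lose a power of the dimension on other convex sets \cite{Birge,Chat}, ellipsoids included \cite{Zhang}. In sparse regression there are designs on which all coordinate-separable convex penalties miss the optimal rate \cite{ZWJ}. For certain priors, every convex penalty stays away from the Bayes risk \cite{CM}.

Accordingly, the estimates known to be near-optimal for general matrices are mostly built on other principles, and each comes with restrictions. Affine estimates are near-optimal for a linear form on any convex set \cite{Don}. Juditsky and Nemirovski proved near-optimality of linear estimates when $\cX$ and the unit ball of the norm conjugate to $\|\cdot\|$ are spectratopes \cite{JNlin}. To get past the failures of linear and Maximum Likelihood estimates they developed {\sl polyhedral} estimates \cite{JNpoly}, and showed these to be near-optimal in the spectratopic case and in some diagonal problems. For the Euclidean prediction error there are near-optimal procedures on $\|\cdot\|_1$-balls with any design \cite{Zhang} and, with direct observations, on balls of symmetric norms \cite{NeySym}. For the same loss, a construction based on packings is optimal on all bounded convex sets \cite{Ney}. On nonconvex sets one resorts to mixtures of estimates \cite{YB,LB,DT,DRZ}.

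We are about to show that, as far as statistical accuracy is concerned, the single scheme (\ref{reg}) serves in very general situations.

\bigskip\par\noindent\textbf{Motivating example.}
Let $m=n=1$ and $A=B=\sigma=1$, and let the signal take the values $\pm a$ with probabilities $1/2$. Every estimate (\ref{reg}) is a nondecreasing function of $\omega$ with slope at most 1. The posterior mean $a\tanh(a\omega)$ has slope $a^2$ at the origin. Thus for $a>1$ no convex penalty produces it, although a nonconvex one does \cite{Grib}.

Let us try to reproduce the noise instead of the signal. Denoting by $F_\omega$ and $F_\xi$ the distribution functions of $\omega$ and $\xi$, put
$$
\wh x(\omega)=\omega-F_\xi^{-1}(F_\omega(\omega)).
$$
The residual $\omega-\wh x(\omega)$ is {\sl exactly} standard Gaussian. Since $F_\xi(\omega-a)\leq F_\omega(\omega)\leq F_\xi(\omega+a)$, the estimate takes its values in $[-a,a]$. We shall see that it stems from a convex penalty, and that its mean squared error is at most $2\ln2$ for every $a$. All four properties have counterparts for arbitrary priors in any dimension.

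\subsection{Transport estimate}
Given a prior, let $Q$ be the Brenier map which carries the law of the observation to the law of the noise. We call $\omega-Q(\omega)$ the {\sl transport estimate} of $Ax$. Caffarelli's contraction theorem implies that it is of the form $A\wh x^\phi(\omega)$ with a convex $\phi$. A maximum principle shows that it never leaves the closed convex hull of the support of $Ax$. Convex regularized estimates of $Ax$ form a convex set, so the minimax theorem turns bounds for individual priors into worst-case bounds. This yields the following results.
\begin{enumerate}
\item {\sl Arbitrary $A$, $B$ and norm} (Theorem \ref{thm:norm}). When $\cX$ is convex, compact and symmetric, there is a convex penalty whose risk is at most $28+6\ln m$ times the minimax risk. For every convex compact $\cX$, symmetric or not, there is a convex penalty whose risk is at most 6 times the risk bound of any polyhedral estimate of \cite{JNpoly}.
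\item {\sl Oracle inequalities} (Theorem \ref{thm:KL}). For any points $x_1,\ldots,x_M$ and any $A$ there is a convex penalty such that
$$
\bE\|A(\wh x^\phi-x)\|_2^2\leq\min_{j\leq M}\|A(x_j-x)\|_2^2+2\sigma^2\ln M\qquad\forall x\in\bR^n.
$$
A similar bound holds with any prior of finite second moment in place of the uniform distribution on the $x_j$. No estimate can improve the constant 2.
\item {\sl Arbitrary signal sets} (Theorem \ref{thm:sets}). Let $\Opt(\tau)$ be the minimax squared prediction risk on a bounded set $\cX$ at noise level $\tau$. Within a logarithmic factor, the best squared prediction risk of convex regularization equals $\sup_{t\geq1}t^{-2}\Opt(t\sigma)$. In particular, convex regularization is nearly minimax on every star-shaped set.
\end{enumerate}

The construction and these theorems are, to our knowledge, new. The tools are borrowed. The description of (\ref{reg}) in terms of proximal maps is due to Moreau \cite{Moreau}. Applying the maximum principle to the differentiated Monge--Amp\`ere equation is Caffarelli's method \cite{Caf00}, and the elliptic operator which arises was studied by Kolesnikov \cite{Kol}. The comparison of a trace with a log-determinant comes from the proofs of Talagrand's transport inequality \cite{Tal,CE}. Our approach was suggested by the works \cite{CDG,GJ}, which relate the convex order to monotone decompositions of a sum and to gradient contractions. Optimal transport has been applied to denoising before \cite{GS}, with the law of the signal as the target.

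The rest of the text proceeds as follows. Section \ref{sec:gen} states the problem and constructs the transport estimate. Section \ref{sec:pred} deals with the prediction error on arbitrary sets, and Section \ref{sec:norm} with arbitrary norms on convex sets. The appendix contains the facts on optimal transport that we quote, and the longer proofs.

\section{Problem of interest and generic regularized estimate}\label{sec:gen}
\subsection{The problem}
The data of the problem are
\begin{itemize}
\item a nonempty bounded {\sl signal set} $\cX\subset\bR^n$;
\item a {\sl sensing matrix} $A\in\bR^{m\times n}$ and a noise level $\sigma>0$, which specify observation (\ref{obs});
\item a {\sl decoding matrix} $B\in\bR^{\nu\times n}$ and a norm $\|\cdot\|$ on $\bR^\nu$.
\end{itemize}
The risk of a Borel estimate $\wh w:\bR^m\to\bR^\nu$ and the minimax risk are
$$
\Risk[\wh w|\cX]=\sup_{x\in\cX}\bE\|\wh w(Ax+\sigma\xi)-Bx\|,\qquad
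\RiskOpt[\cX]=\inf_{\wh w}\Risk[\wh w|\cX].
$$
For the prediction problem, where $B=A$ and the norm is Euclidean, we use the squared error and display the noise level:
$$
\Opt(\tau)=\inf_{\wh w}\sup_{x\in\cX}\bE\|\wh w(Ax+\tau\xi)-Ax\|_2^2.
$$

\paragraph{Notation.} We put $\Xs=\half(\cX-\cX)$ and let $D$ be the radius of the smallest Euclidean ball containing $A\cX$. We write $\gamma$ for the density of $\cN(0,I_m)$, $\KL$ for the Kullback--Leibler divergence, and $I(\cdot\,;\cdot)$ for the mutual information. The Fenchel conjugate of $\psi$ is $\psi^*$. For a proper closed convex $f$, the minimizer of $\half\|y-v\|_2^2+f(v)$ in $v$ is $\prox_f(y)$.

Replacing $A,\omega,\phi$ with $A/\sigma,\omega/\sigma,\phi/\sigma^2$ does not affect the minimizers in (\ref{reg}). For this reason {\sl we take $\sigma=1$ in all proofs.}

\subsection{Generic regularized estimate}
A {\sl penalty} is a proper closed convex function $\phi:\bR^n\to\bR\cup\{+\infty\}$ for which (\ref{reg}) is solvable for every $\omega$. The estimate $\wh x^\phi$ is any Borel selection of minimizers; our bounds hold for all such selections.

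It is more convenient to design the map $\omega\mapsto A\wh x^\phi(\omega)$ than the penalty. For a closed convex set $\cY\subset\bR^m$, let
$$
\cP(\cY)=\left\{P=\nabla\psi:\ \psi\hbox{ and }\half\|\cdot\|_2^2-\psi\hbox{ are convex on }\bR^m,\ \ P(\bR^m)\subset\cY\right\}.
$$
Functions $\psi$ of this kind are differentiable, and their gradients are 1-Lipschitz \cite{Moreau}.

\begin{proposition}\label{prop:prox}
Let $\cU$ be either $\bR^n$ or a convex compact subset of $\bR^n$, and let $P\in\cP(A\cU)$. There is a penalty $\phi$, equal to $+\infty$ outside $\cU$, such that for every $\omega$ the minimizers in {\em(\ref{reg})} are exactly the points $u\in\cU$ with $Au=P(\omega)$.
\end{proposition}
\textbf{Proof.} Let $P=\nabla\psi$ and $\chi=\half\|\cdot\|_2^2-\psi$. The function
$$
f(v):=\psi^*(v)-\half\|v\|_2^2=\sup_z\left[\chi(v+z)-\half\|z\|_2^2\right]
$$
is closed and convex, being a supremum of finite convex functions. Let $\phi(u)=f(Au)$ on $\cU$ and $\phi=+\infty$ elsewhere. For $u\in\cU$, the objective of (\ref{reg}) equals
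$$
\half\|\omega\|_2^2+\psi^*(Au)-\omega^TAu\ \geq\ \half\|\omega\|_2^2-\psi(\omega),
$$
with equality if and only if $Au=\nabla\psi(\omega)$. Such a $u\in\cU$ exists because $P(\omega)\in A\cU$. \qed

\bigskip\par\noindent\textbf{What is ahead.} We have three tasks:
\begin{enumerate}
\item to associate a good element of $\cP(\cY)$ with every prior;
\item to pass from priors to worst-case guarantees;
\item to compare the resulting bounds with the minimax risk.
\end{enumerate}
The first two are handled in the remainder of this section, and the third in Sections \ref{sec:pred} and \ref{sec:norm}.

\subsection{Specifying the estimate for a given prior}
Let $\rho$ be a probability distribution on $\bR^m$ with finite second moment, and let
$$
p_\rho(y)=\int\gamma(y-\mu)\rho(d\mu)
$$
be the density of $Y=X+G$, where $X\sim\rho$ and $G\sim\cN(0,I_m)$ are independent. The function $V=-\ln p_\rho$ is $C^\infty$, and differentiation gives
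\begin{equation}\label{tweedie}
\nabla V(y)=y-\bE\{X|Y=y\},\qquad \nabla^2V(y)=I_m-\mathrm{Cov}\{X|Y=y\}\preceq I_m.
\end{equation}
By the results quoted in Section \ref{app:ot}, there is a $C^\infty$ convex function $\Phi$ such that $Q=\nabla\Phi$ is a diffeomorphism of $\bR^m$ carrying $p_\rho$ to $\gamma$, and
\begin{equation}\label{MA}
0\prec\nabla^2\Phi\preceq I_m,\qquad p_\rho(y)=\gamma(Q(y))\det\nabla^2\Phi(y).
\end{equation}
The {\sl transport estimate} associated with $\rho$ is
$$
P_\rho(y)=y-Q(y).
$$

\begin{proposition}\label{prop:main}
Let $\cY$ be the closed convex hull of the support of $\rho$.\\
{\em(i)} $P_\rho\in\cP(\cY)$.\\
{\em(ii)} With $X,G,Y$ as above, $P_\rho(Y)-X=G-G'$, where $G'\sim\cN(0,I_m)$.\\
{\em(iii)} For every $\mu\in\bR^m$,
\begin{equation}\label{pointwise}
\bE\|P_\rho(\mu+G)-\mu\|_2^2\leq 2\,\KL\big(\cN(\mu,I_m)\,\|\,p_\rho\big).
\end{equation}
\end{proposition}
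\textbf{Proof.} (i): We have $P_\rho=\nabla\psi$ with $\psi=\half\|\cdot\|_2^2-\Phi$, and both $\psi$ and $\Phi$ are convex by (\ref{MA}). The inclusion $P_\rho(\bR^m)\subset\cY$ is proved in Section \ref{app:range}.

(ii): Take $G'=Q(Y)$. Note that $G$ and $G'$ are in general dependent.

(iii): Let $Q$ and $S=\nabla^2\Phi$ be evaluated at $\mu+G$. The map $Q$ is smooth and Lipschitz, so Gaussian integration by parts gives $\bE\{G^TQ\}=\bE\,\Tr(S)$. Hence
$$
\bE\|P_\rho(\mu+G)-\mu\|_2^2=\bE\|G-Q\|_2^2=m+\bE\|Q\|_2^2-2\bE\,\Tr(S).
$$
On the other hand, by (\ref{MA}),
$$
2\,\KL\big(\cN(\mu,I_m)\,\|\,p_\rho\big)=2\bE\ln\frac{\gamma(G)}{\gamma(Q)\det S}=-m+\bE\|Q\|_2^2-2\bE\ln\det S.
$$
The second quantity exceeds the first by $2\bE\{\Tr(S)-m-\ln\det S\}$. This is nonnegative because $s-1-\ln s\geq0$ for $s>0$. \qed

\subsection{From priors to worst-case guarantees}
\begin{lemma}\label{lem:minimax}
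Let $\cS\subset\bR^m$ be nonempty and bounded, let $\cY$ be its closed convex hull, and let $F:\bR^m\to\bR$ be convex. Assume that for some $r$ and every finitely supported distribution $\rho$ on $\cS$,
$$
\bE F\big(P_\rho(X+G)-X\big)\leq r\qquad\hbox{when }X\sim\rho.
$$
Then there is $P\in\cP(\cY)$ such that $\bE F(P(\mu+G)-\mu)\leq r$ for all $\mu\in\cS$.
\end{lemma}
For proof, see Section \ref{app:minimax}.

\section{Risk of convex regularization, I. Prediction on arbitrary sets}\label{sec:pred}
\subsection{Oracle inequalities}
\begin{theorem}\label{thm:KL}
Let $\pi$ be a probability distribution on $\bR^n$ with finite second moment, and let $q=\int\cN(Az,\sigma^2I_m)\,\pi(dz)$. There is a penalty $\phi$ such that
\begin{equation}\label{KLbound}
\bE\|A(\wh x^\phi-x)\|_2^2\leq2\sigma^2\,\KL\big(\cN(Ax,\sigma^2I_m)\,\|\,q\big)\qquad\forall x\in\bR^n.
\end{equation}
In particular, if $\pi$ assigns masses $\pi_j>0$ to points $x_j$, then
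\begin{equation}\label{oracle}
\bE\|A(\wh x^\phi-x)\|_2^2\leq\inf_j\left\{\|A(x_j-x)\|_2^2+2\sigma^2\ln(1/\pi_j)\right\}\qquad\forall x\in\bR^n.
\end{equation}
\end{theorem}
\textbf{Proof.} Let $\rho$ be the image of $\pi$ under $A$. By Proposition \ref{prop:main}.i, $P_\rho\in\cP(A\bR^n)$. Proposition \ref{prop:prox} therefore provides a penalty with $A\wh x^\phi=P_\rho$, and (\ref{KLbound}) is (\ref{pointwise}). To get (\ref{oracle}), bound $q$ from below by $\pi_j\cN(Ax_j,I_m)$. \qed

\paragraph{Discussion.} Bounds of this type are classical for Bayesian mixtures, exponential weights and $Q$-aggregation \cite{YB,LB,DT,DRZ}. The point of Theorem \ref{thm:KL} is that a convex penalty attains them, whatever the geometry of the points $x_j$.

The factor 2 cannot be reduced by any estimate. Indeed, let $A=I_M$, let $\delta\in(0,2)$, and let $x_j$ be the standard basis vectors multiplied by $\sigma\sqrt{(2-\delta)\ln M}$. The minimax squared risk on $\{x_1,\ldots,x_M\}$ is then $(2-\delta-o(1))\sigma^2\ln M$ as $M\to\infty$, cf.\ \cite{DJHS}.

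Deviation bounds come at no extra cost. The error $\|A(\wh x^\phi-x)\|_2$ is a $\sigma$-Lipschitz function of $\xi$. Hence it exceeds its mean by more than $\sigma\sqrt{2\ln(1/\epsilon)}$ with probability at most $\epsilon$.

\subsection{Illustration: sparse signals}
Let $A$ be arbitrary. For $J\subset\{1,\ldots,n\}$, let $\Pi_J$ be the orthoprojector onto the span of the columns of $A$ indexed by $J$. Build a prior as follows. Draw $s$ uniformly from $\{1,\ldots,n\}$, draw $J$ uniformly among the sets of size $s$, and draw an integer $k\geq0$ with probability $\frac78\,8^{-k}$. Finally, draw a Gaussian $z$ such that $Az\sim\cN(0,4^k\sigma^2\Pi_J)$. This prior can be taken to have finite second moment.

Let $x$ be supported on a set $J$ of size $s\geq1$, and let $k\geq0$ be the least integer with $4^k\geq\|Ax\|_2^2/\sigma^2$. Then
$$
2\,\KL\big(\cN(Ax,\sigma^2I_m)\,\|\,\cN(0,\sigma^2[I_m+4^k\Pi_J])\big)\leq1+s\ln(1+4^k),
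$$
and the component $(J,k)$ has weight at least $\frac78\,8^{-k}n^{-s-1}$. By (\ref{KLbound}), a single convex penalty ensures that
$$
\bE\|A(\wh x^\phi-x)\|_2^2\leq O(1)\,\sigma^2s\ln\big(2n+\|Ax\|_2/\sigma\big)
$$
for all $s\geq1$ and all $s$-sparse $x$, where $O(1)$ is an absolute constant. No condition on the design is involved. Thus the obstruction found in \cite{ZWJ} is due to separability of the penalty, and convexity by itself does no harm.

\subsection{The best risk attainable on a given set}
Let $A\cX$ contain at least two points, and put
$$
\mS=\sup_{t\geq1}t^{-2}\Opt(t\sigma),
$$
so that $0<\Opt(\sigma)\leq\mS\leq D^2$.

\begin{theorem}\label{thm:sets}
For every bounded set $\cX$ and every matrix $A$ as above,
\begin{equation}\label{twosided}
\mS\ \leq\ \inf_\phi\,\sup_{x\in\cX}\bE\|A(\wh x^\phi-x)\|_2^2\ \leq\ \mS\left[1+\ln(D^2/\mS)\right],
\end{equation}
where the infimum is over all penalties. If $\cX$ is star-shaped, then $\mS=\Opt(\sigma)$.
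\end{theorem}
\textbf{Proof.} {\bf 1$^o$.} Let $X$ have a finitely supported distribution $\rho$ on $A\cX$. Denote by $e(s)$ the mean squared error of the posterior mean of $X$ given $X+s^{-1/2}G$. A Bayes risk does not exceed the minimax risk, so $e(s)\leq\min[D^2,\mS/s]$ for $0<s\leq1$. Integrating (\ref{pointwise}) against $\rho$ and using the identity $2I(X;X+G)=\int_0^1e(s)ds$ of \cite{GSV}, we get
$$
\bE\|P_\rho(X+G)-X\|_2^2\leq2I(X;X+G)\leq\int_0^1\min[D^2,\mS/s]\,ds=\mS\left[1+\ln(D^2/\mS)\right].
$$
Lemma \ref{lem:minimax} with $F=\|\cdot\|_2^2$, followed by Proposition \ref{prop:prox} with $\cU=\bR^n$, yields the upper bound.

\noindent{\bf 2$^o$.} The lower bound rests on a scaling property of proximal maps, cf.\ \cite{OH}. Let $\phi$ be a penalty and let $f$ be the closure of the convex function $v\mapsto\inf\{\phi(u):Au=v\}$. Since (\ref{reg}) is solvable, $f$ is proper and $A\wh x^\phi=\prox_f$. Fix $\mu\in A\cX$ and a realization of $\xi$. For $t\geq1$ define $z_t$ by
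$$
\prox_{tf}(\mu+t\xi)=\mu+tz_t .
$$
The optimality condition reads $\xi-z_t\in\partial f(\mu+tz_t)$. Monotonicity of $\partial f$ gives $(z_1-z_t)^T(tz_t-z_1)\geq0$, whence, by the Cauchy inequality,
$$
\big(t\|z_t\|_2-\|z_1\|_2\big)\big(\|z_t\|_2-\|z_1\|_2\big)\leq0 .
$$
This forces $\|z_t\|_2\leq\|z_1\|_2$. So the squared risk of the estimate $\prox_{tf}$ at noise level $t$ is at most $t^2$ times the squared risk of $\prox_f$ at noise level 1. The former is at least $\Opt(t)$, and the lower bound follows.

\noindent{\bf 3$^o$.} Let $\cX$ be star-shaped, with center at the origin after a shift. For $t\geq1$ and $x\in\cX$, the vector $(Ax+t\xi)/t$ is an observation of $x/t\in\cX$ at noise level 1. Hence $\Opt(t)\leq t^2\Opt(1)$. \qed

\paragraph{Discussion.} Star-shaped sets include all convex sets, the $\ell_q$-balls with $q<1$, and the intersections of cones with balls centered at the origin, such as bounded sets of sparse vectors or of low rank matrices and tensors. On all of them convex regularization is nearly minimax for every $A$.

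Theorem \ref{thm:sets} also identifies the only way in which convex regularization can fail in prediction by more than a logarithmic factor: the minimax squared risk must grow faster than the noise variance. This happens, for example, for $\cX=\{-a,a\}^m$ and $A=I_m$ with $a\gg\sigma$. There $\mS$ is of order $m\sigma^2$, while $\Opt(\sigma)\to0$ as $a\to\infty$.

\section{Risk of convex regularization, II. Arbitrary norms}\label{sec:norm}
\subsection{Outline}
Throughout this section $\cX$ is convex and compact, while $A$, $B$ and $\|\cdot\|$ are arbitrary. A Euclidean bound on $A(\wh x-x)$ is now too crude. We use instead items (i) and (ii) of Proposition \ref{prop:main}. Together they say that half of the error of the transport estimate lies in $\Xs$, and that its image under $A$ is sub-Gaussian.

Call a random vector $Z$ {\sl admissible} if it takes values in $\Xs$ and
$$
\bE\exp\{h^TAZ\}\leq\exp\{\half\sigma^2\|h\|_2^2\}\qquad\forall h\in\bR^m.
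$$
Put
$$
\mM=\sup\left\{\bE\|BZ\|:\ Z\hbox{ is admissible}\right\},\qquad
\Omega(t)=\max\left\{\|Bz\|:\ z\in\Xs,\ \|Az\|_2\leq t\right\}.
$$
The function $\Omega$ is the usual modulus of continuity \cite{Don}. It is nonnegative, nondecreasing and concave, so that
\begin{equation}\label{concave}
\Omega(t)\leq(1+t/\sigma)\,\Omega(\sigma),\qquad t\geq0.
\end{equation}
If $z\in\Xs$ and $\|Az\|_2\leq\sigma$, then $z$ multiplied by a random sign is admissible. Hence $\Omega(\sigma)\leq\mM$.

We first bound the risk of a suitable penalty in terms of $\mM$, and then bound $\mM$ in terms of the minimax risk.

\subsection{Specifying the penalty}
\begin{proposition}\label{prop:upper}
There is a penalty $\phi$, equal to $+\infty$ outside $\cX$, such that
\begin{equation}\label{upper}
\Risk[B\wh x^\phi|\cX]\leq2\mM+4\Omega(\sigma).
\end{equation}
Moreover, for all $x\in\cX$ and $\epsilon\in(0,1)$, with probability at least $1-\epsilon$,
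\begin{equation}\label{uppertail}
\|B(\wh x^\phi-x)\|\leq2\mM+\big[4+\sqrt{2\ln(1/\epsilon)}\big]\,\Omega(\sigma).
\end{equation}
\end{proposition}
\textbf{Proof.} {\bf 1$^o$.} Since $A$ may have a kernel, we first transfer the loss to the observation space. The function
$$
F(v)=\min_{z\in\Xs}\left\{\|Bz\|+\Omega(1)\|Az-v\|_2\right\}
$$
is convex and $\Omega(1)$-Lipschitz on $\bR^m$. For $z,z'\in\Xs$ we have $\half(z'-z)\in\Xs$, so by (\ref{concave})
$$
\|Bz'\|\leq\|Bz\|+2\Omega\big(\half\|A(z'-z)\|_2\big)\leq\|Bz\|+\Omega(1)\|Az-Az'\|_2+2\Omega(1).
$$
Consequently,
\begin{equation}\label{sandwich}
F(Az')\leq\|Bz'\|\leq F(Az')+2\Omega(1)\qquad\forall z'\in\Xs.
\end{equation}

\noindent{\bf 2$^o$.} For $v\in A\cX$, let $u(v)$ be the point of least Euclidean norm in $\{u\in\cX:Au=v\}$; this is a Borel function of $v$. Let $X$ have a finitely supported distribution $\rho$ on $A\cX$, and let $Y=X+G$. By Proposition \ref{prop:main}.i, $P_\rho(Y)\in A\cX$, so
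$$
Z=\half\left[u(P_\rho(Y))-u(X)\right]\in\Xs
$$
is well defined. By Proposition \ref{prop:main}.ii, $AZ=\half(G-G')$. Convexity of the exponential gives
$$
\bE\exp\{h^TAZ\}\leq\half\bE\exp\{h^TG\}+\half\bE\exp\{-h^TG'\}=\exp\{\half\|h\|_2^2\}.
$$
Thus $Z$ is admissible, and (\ref{sandwich}) implies $\bE F\big(\half[P_\rho(Y)-X]\big)\leq\bE\|BZ\|\leq\mM$.

\noindent{\bf 3$^o$.} By Lemma \ref{lem:minimax} there is $P\in\cP(A\cX)$ such that, for every $x\in\cX$, the function
$$
g_x(\xi)=2F\big(\half[P(Ax+\xi)-Ax]\big)
$$
has expectation at most $2\mM$. Let $\phi$ be the penalty given by Proposition \ref{prop:prox} with $\cU=\cX$. Applying (\ref{sandwich}) to $z'=\half(\wh x^\phi-x)$, we get $\|B(\wh x^\phi-x)\|\leq g_x(\xi)+4\Omega(1)$. This proves (\ref{upper}). Since $g_x$ is $\Omega(1)$-Lipschitz, (\ref{uppertail}) follows from Gaussian concentration. \qed

\subsection{Near-optimality}
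Put $d=\max\{1,\min[m,D^2/\sigma^2]\}$.

\begin{lemma}\label{lem:lower}
We have
$$
\Omega(\sigma)\leq3.2\,\RiskOpt[\Xs],\qquad
\mM\leq4\lceil\log_4d\rceil\,\RiskOpt[\Xs]+\Omega(\sigma).
$$
\end{lemma}
For proof, see Section \ref{app:lower}.

To state the result, recall that a polyhedral estimate \cite{JNpoly} is specified by a tolerance $\epsilon_0\in(0,1)$ and a {\sl contrast matrix} $H\in\bR^{m\times N}$ whose columns $h$ satisfy $\sigma\sqrt{2\ln(2N/\epsilon_0)}\,\|h\|_2\leq1$. With probability at least $1-\epsilon_0$, its error does not exceed
$$
\mR[H]=\max\left\{\|Bz\|:\ z\in2\Xs,\ \|H^TAz\|_\infty\leq2\right\}.
$$

\begin{theorem}\label{thm:norm}
For every convex compact set $\cX$, all matrices $A,B$, every $\sigma>0$ and every norm $\|\cdot\|$, there is a penalty $\phi$ with the following properties.\\
{\em(i)} $\Risk[B\wh x^\phi|\cX]\leq(28+6\ln d)\,\RiskOpt[\Xs]$. In particular, if $\cX$ has a center of symmetry, then
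$$
\Risk[B\wh x^\phi|\cX]\leq(28+6\ln d)\,\RiskOpt[\cX],\qquad d\leq m .
$$
{\em(ii)} For all $x\in\cX$ and $\epsilon\in(0,1)$, with probability at least $1-\epsilon$,
$$
\|B(\wh x^\phi-x)\|\leq\big(28+6\ln d+5\sqrt{\ln(1/\epsilon)}\big)\,\RiskOpt[\Xs].
$$
{\em(iii)} $\Risk[B\wh x^\phi|\cX]\leq6\,\mR[H]$ for every contrast matrix $H$, with any number of columns.
\end{theorem}
\textbf{Proof.} Take $\phi$ from Proposition \ref{prop:upper}. By Lemma \ref{lem:lower},
$$
2\mM+4\Omega(1)\leq\big(8\lceil\log_4d\rceil+19.2\big)\RiskOpt[\Xs]\leq(28+6\ln d)\,\RiskOpt[\Xs].
$$
Together with (\ref{upper}), (\ref{uppertail}) and $3.2\sqrt2<5$, this gives (i) and (ii). The special case in (i) holds because a convex set with a center of symmetry is a shift of $\Xs$.

For (iii), let $Z$ be admissible. The standard bound on the maximum of sub-Gaussian variables yields
$$
\bE\|H^TAZ\|_\infty\leq\sqrt{2\ln(2N)}\,\big/\sqrt{2\ln(2N/\epsilon_0)}\leq1 .
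$$
With $\theta=1+\|H^TAZ\|_\infty$, the vector $2Z/\theta$ is feasible for the problem defining $\mR[H]$. So $\|BZ\|\leq\half\theta\,\mR[H]$, and therefore $\mM\leq\mR[H]$. It remains to use (\ref{upper}) and $\Omega(1)\leq\mM$. \qed

\paragraph{Discussion.} Theorem \ref{thm:norm} assumes no relation between $\cX$, $A$, $B$ and the norm. It applies both to the $\|\cdot\|_1$-ball, where linear estimates fail, and to the symmetric sets on which Maximum Likelihood fails. For symmetric sets, these failures can always be repaired by a better choice of convex penalty. Since $d\leq\max[1,D^2/\sigma^2]$, the logarithmic factor does not grow when a discretization of an infinite-dimensional problem is refined, provided $D/\sigma$ stays bounded.

Three limitations should be pointed out. First, in contrast to the estimates of \cite{JNlin,JNpoly}, our penalties come with no guarantee of efficient computability. They involve an optimal transport problem in dimension $m$ and, in Theorems \ref{thm:sets} and \ref{thm:norm}, a minimax argument. Second, the noise is Gaussian with known level, and the proofs do not cover the sub-Gaussian, Discrete and Poisson schemes of \cite{JNpoly}. Third, for a general norm and a nonsymmetric $\cX$, our benchmark is the minimax risk on $\Xs$. We do not know whether it can be replaced by the minimax risk on $\cX$, nor whether the factor $\ln d$ is necessary.

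\appendix
\section{Appendix}
\subsection{Summary of facts on optimal transport}\label{app:ot}
Let $e^{-V}$ be a probability density on $\bR^m$ with finite second moment, where $V\in C^\infty(\bR^m)$. We use three published results.
\begin{enumerate}
\item {[existence \cite{Brenier}]} There is a convex function $\Phi$ whose gradient carries the density $e^{-V}$ to $\gamma$.
\item {[regularity \cite{Caf92}; see \cite{CF} for densities on the entire space]} Since both densities are smooth and positive, $\Phi\in C^\infty(\bR^m)$ and $\nabla^2\Phi\succ0$. The map $\nabla\Phi$ is a diffeomorphism of $\bR^m$ onto $\bR^m$, and $e^{-V}=\gamma(\nabla\Phi)\det\nabla^2\Phi$ everywhere.
\item {[contraction \cite{Caf00}; see \cite{CP} for this formulation]} If $\nabla^2V\preceq I_m$ everywhere, then $\nabla^2\Phi\preceq I_m$ everywhere.
\end{enumerate}
The third statement does not require convexity of $V$. This is why it applies to every prior, see (\ref{tweedie}).

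\subsection{Proofs}
\subsubsection{Completing the proof of Proposition \ref{prop:main}}\label{app:range}
We are to show that $P_\rho(\bR^m)\subset\cY$. Fix $h\in\bR^m$ and $c\in\bR$ such that $h^Tv\leq c$ on $\cY$. As $\cY$ is closed and convex, it suffices to prove that
$$
w(y):=h^TP_\rho(y)=h^Ty-\Phi_h(y),\qquad\Phi_h:=h^T\nabla\Phi,
$$
is at most $c$ everywhere.

\paragraph{1$^o$.} Consider the elliptic operator
$$
\cL f=\Tr\big([\nabla^2\Phi]^{-1}\nabla^2f\big)-\nabla\Phi^T\nabla f .
$$
By (\ref{MA}),
$$
V=\half\|\nabla\Phi\|_2^2-\ln\det\nabla^2\Phi+\tfrac m2\ln(2\pi).
$$
Differentiating this identity along $h$ gives $h^T\nabla V=-\cL\Phi_h$. Besides, $\cL$ maps the function $y\mapsto h^Ty$ to $-\Phi_h$. Using (\ref{tweedie}), we obtain
$$
\cL w=-\Phi_h+h^T\nabla V=-\Phi_h+h^Ty-h^T\bE\{X|Y=y\}.
$$
Since $h^TX\leq c$ almost surely, it follows that
\begin{equation}\label{resolvent}
w-\cL w=h^T\bE\{X|Y=y\}\leq c .
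\end{equation}
Note also that
\begin{equation}\label{barrier}
\cL\Phi=m-\|\nabla\Phi\|_2^2\leq m .
\end{equation}

\paragraph{2$^o$.} The gradient of $\Phi$ takes every value, so $\Phi^*$ is finite everywhere. Therefore $\Phi(y)/\|y\|_2\to\infty$ as $\|y\|_2\to\infty$. Adding a constant, we may assume that $\Phi\geq0$. The function $w$ is Lipschitz by (\ref{MA}). Hence for every $\delta>0$ the function $w-\delta\Phi$ attains its maximum at some point $y_\delta$.

At this point the gradient of $w-\delta\Phi$ vanishes and its Hessian is negative semidefinite, so $\cL(w-\delta\Phi)(y_\delta)\leq0$. By (\ref{resolvent}) and (\ref{barrier}),
$$
w(y_\delta)\leq c+\cL w(y_\delta)\leq c+\delta\,\cL\Phi(y_\delta)\leq c+\delta m .
$$
Thus for every $y$,
$$
w(y)-\delta\Phi(y)\leq w(y_\delta)-\delta\Phi(y_\delta)\leq c+\delta m.
$$
Letting $\delta\to+0$, we get $w(y)\leq c$. \qed

\subsubsection{Proof of Lemma \ref{lem:minimax}}\label{app:minimax}
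The set $\cP(\cY)$ is convex, and consists of 1-Lipschitz maps with values in the compact set $\cY$. It is closed under locally uniform convergence. Indeed, normalize the potentials by $\psi(0)=0$. Locally uniform convergence of their gradients then implies convergence of the potentials to a function whose gradient is the limiting map, and both convexity requirements pass to the limit. By the Arzel\`a--Ascoli theorem, $\cP(\cY)$ is compact in this topology.

For a finitely supported distribution $\rho$ on $\cS$ put
$$
K(P,\rho)=\int\bE F\big(P(\mu+G)-\mu\big)\rho(d\mu).
$$
This function is affine in $\rho$ and convex in $P$. It is continuous in $P$ by dominated convergence, since $F$ is continuous and bounded on $\cY-\cY$. The minimax theorem \cite{Sion} gives
$$
\min_{P\in\cP(\cY)}\sup_\rho K(P,\rho)=\sup_\rho\min_{P\in\cP(\cY)}K(P,\rho).
$$
By Proposition \ref{prop:main}.i, $P_\rho\in\cP(\cY)$, so the right hand side is at most $\sup_\rho K(P_\rho,\rho)\leq r$. A minimizer on the left has the required property, as is seen by taking point masses for $\rho$. \qed

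\subsubsection{Proof of Lemma \ref{lem:lower}}\label{app:lower}
Write $R=\RiskOpt[\Xs]$.

\paragraph{1$^o$.} Let $z\in\Xs$ with $\|Az\|_2\leq1$, and let $p_\pm$ be the densities of $\cN(\pm Az,I_m)$. For every estimate $\wh w$,
$$
\Risk[\wh w|\Xs]\geq\half\int\big[\|\wh w-Bz\|p_++\|\wh w+Bz\|p_-\big]\geq\|Bz\|\int\min[p_+,p_-].
$$
The last integral is at least $2\,\mathrm{Prob}\{\cN(0,1)>1\}>0.317$. Hence $\Omega(1)\leq3.2R$.

\paragraph{2$^o$.} Let $Z$ be admissible, let $G\sim\cN(0,I_m)$ be independent of $Z$, and put
$$
Y=AZ+2G,\qquad Z^+=\bE\{Z|Y\}.
$$
By convexity of $\Xs$ and Jensen's inequality, $Z^+$ is admissible. We claim that
\begin{equation}\label{step}
(a)\ \ \bE\|BZ\|\leq\bE\|BZ^+\|+4R,\qquad(b)\ \ \bE\|AZ^+\|_2^2\leq\tfrac14\bE\|AZ\|_2^2 .
\end{equation}

To prove $(a)$, note that $Y/2$ is an observation of $Z/2\in\Xs$ at noise level 1. Thus for every estimate $\wh w$, the vector $W=2\wh w(Y/2)$ satisfies $\bE\|BZ-W\|\leq2\Risk[\wh w|\Xs]$. As $W$ is a function of $Y$, Jensen's inequality gives $\bE\|BZ^+-W\|\leq\bE\|BZ-W\|$. So $\bE\|BZ-BZ^+\|\leq4\Risk[\wh w|\Xs]$, and taking the infimum over $\wh w$ yields $(a)$.

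To prove $(b)$, we bound a conditional mean by mutual information. This is a standard use of the variational formula for entropy, cf.\ \cite{BG}. Let $\pi$ be the law of $Z$ and $\pi_y$ its conditional law given $Y=y$. For every $h$,
$$
h^T\bE\{AZ|Y=y\}\leq\KL(\pi_y\|\pi)+\ln\bE\exp\{h^TAZ\}\leq\KL(\pi_y\|\pi)+\half\|h\|_2^2 .
$$
Choosing $h=\bE\{AZ|Y=y\}$ and averaging over $y$, we get $\bE\|AZ^+\|_2^2\leq2I(Z;Y)$. On the other hand,
$$
I(Z;Y)\leq\bE\,\KL\big(\cN(AZ,4I_m)\,\|\,\cN(0,4I_m)\big)=\tfrac18\bE\|AZ\|_2^2 ,
$$
and $(b)$ follows.

\paragraph{3$^o$.} Let $Z_0$ be admissible. Then $AZ_0$ has zero mean and covariance $\preceq I_m$. Also $\|AZ_0\|_2\leq D$, because $Z_0\in\Xs$. Hence $\bE\|AZ_0\|_2^2\leq d$.

Define $Z_{j+1}=Z_j^+$, with fresh noise at each step, and let $k=\lceil\log_4d\rceil$. By (\ref{step}.$b$), $\bE\|AZ_k\|_2^2\leq1$. Since $\Omega$ is concave and nondecreasing,
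$$
\bE\|BZ_k\|\leq\bE\,\Omega(\|AZ_k\|_2)\leq\Omega(1).
$$
Applying (\ref{step}.$a$) $k$ times, we arrive at $\bE\|BZ_0\|\leq4kR+\Omega(1)$. It remains to take the supremum over admissible $Z_0$. \qed

\end{document}
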